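# Momentum distribution of a Fermi gas with point interactions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the three-dimensional spin-½ Fermi gas with point interactions, for arbitrary particle numbers. We prove Tan's law $n_\sigma(k)\sim\mathcal C|k|^{-4}$ for the momentum distribution in a weighted $L^2$ sense, with bounds independent of the size of the system. It holds for every scattering length, including the unitary gas. In ground states the contact $\mathcal C$ is strictly positive and is given by the derivative of the energy with respect to the inverse scattering length. For weak attraction we determine the ground state momentum distribution in the thermodynamic limit to leading order, which proves Belyakov's formula for this model. Along the way we obtain the energy to second order.

## 1 Introduction

Point interactions describe forces whose range is negligible compared with every other length, so that only the scattering length $a$ remains. They go back to the early theory of the deuteron [4]. Today they are the standard model for two-component gases of cold fermionic atoms, in which $a$ can be tuned through the whole BCS–BEC crossover (see [5] for a survey). For $N=N_\uparrow+N_\downarrow$ particles of equal mass, in units $\hbar=2m=1$, the formal Hamiltonian is

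$$-\sum_{i=1}^N\Delta_i-g\sum_{i\le N_\uparrow<j}\delta(x_i-x_j).\tag{1.1}$$

In three dimensions this expression has to be renormalized. The resulting quadratic form was constructed in [8, 10].

We are interested in the momentum distribution $n_\sigma(k)$ at positive density, for which there are two classical predictions. Tan [23] found that, at any interaction strength,

$$n_\sigma(k)\sim\frac{\mathcal C}{|k|^4}\quad(|k|\to\infty),\qquad \frac{de}{d(-1/a)}=\frac{\mathcal C}{2\pi}.\tag{1.2}$$

Here $e$ is the energy density, and the same constant $\mathcal C$, the contact, appears in both formulas. These relations have been tested experimentally [22]; see [24] for derivations. At weak coupling, Belyakov [2] computed the deviation of $n_\sigma$ from the Fermi step by perturbation theory (see also [20]).

Rigorous work on (1.1) has concentrated on systems in which one species has few particles. Stability was studied for $N+1$ particles in [7, 17] and for $2+2$ particles in [18], and [17] establishes the Tan relations for the $N+1$ system. In [19], Moser and Seiringer showed that one impurity changes the energy of an ideal Fermi gas by an amount that is bounded independently of the volume. To our knowledge, (1.2) has not been proved when both species have positive density.

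For repulsive potentials, the low-density energy is known to first order [16, 21] and to second order [12, 13], in agreement with the formula of Huang and Yang [15]. Belyakov's formula was recently obtained in an averaged form in [3], for the trial state of [12]. The true ground state is left open there. The lower bounds in these works use the positivity of the potential. A point interaction is attractive, and potentials approximating it are on the verge of binding, so no fixed fraction of the kinetic energy can be spared.

In this paper we prove both predictions for the model (1.1). Our argument at weak coupling resembles that of [19]. There, a localization formula for the singular quadratic form separates the energy into two parts. The singular part is controlled by a stability estimate, and the regular part is compared with the Fermi sea by a positive density Lieb–Thirring inequality [11].

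In our setting the singularities cannot be enclosed in a small box, and localizing the particles one by one would cut close pairs apart. We therefore perform the separation in momentum space, as was done for repulsive potentials in [16]. This requires an estimate on the singular part with the sharp constant, and that estimate turns out to contain Tan's law. An IMS localization in position space is used in the upper bound.

### 1.1 The point interaction model

The particles move on the torus $\mathbb T=(\mathbb R/L\mathbb Z)^3$, $L\ge1$. Wave functions are antisymmetric in the first $N_\uparrow$ and in the last $N_\downarrow$ variables. A *pair* is an index $I=(i,j)$ with $i\le N_\uparrow<j$. We write $r_I=|x_i-x_j|$, and $\Gamma_I$ for the restriction to $x_i=x_j$. For a family $\xi=(\xi_I)$, let

$$\Gamma^*\xi=\sum_I\delta(x_i-x_j)\xi_I,\qquad \|\xi\|^2=\sum_I\|\xi_I\|^2 .$$

Let $H_0=-\sum_i\Delta_i$ and $G=(H_0+1)^{-1}$. The domain $D(F_a)$ consists of the antisymmetric functions $\psi=\phi+G\Gamma^*\xi$ with $\phi\in H^1(\mathbb T^N)$ and $\xi_I\in H^{1/2}(\mathbb T^{N-1})$. This decomposition is unique. For $1/a\in\mathbb R$,

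$$F_a(\psi)=\langle\phi,(H_0+1)\phi\rangle-\|\psi\|^2+\sum_I\Big\langle\xi_I,\Big(\mathcal L-\frac1{8\pi a}\Big)\xi_I\Big\rangle-\sum_{I\ne I'}\langle\xi_I,\Gamma_IG\Gamma_{I'}^*\xi_{I'}\rangle.\tag{1.3}$$

If $P$ is the total momentum of the pair $I$ and $k_l$ are the other momenta, $\mathcal L$ is multiplication by

$$\frac1{8\pi}\Big(\varkappa-\sum_{0\ne z\in L\mathbb Z^3}\frac{e^{-\varkappa|z|}}{|z|}\cos\frac{P\cdot z}2\Big),\qquad 2\varkappa^2=1+\frac{P^2}2+\sum_{l\notin I}k_l^2 .$$

This is the periodic version of the form in [8, 10]; compare [19, Sect. 4.1]. It does not depend on the choice of the spectral parameter $1$, and hence has the usual scaling behavior.

For normalized $\psi$, let $n_\sigma(k)\in[0,1]$ be the occupation of the momentum $k\in(2\pi/L)\mathbb Z^3$ with spin $\sigma$. The contact per unit volume is $\mathcal C(\psi)=\|\xi\|^2/(4L^3)$, so that

$$F_a(\psi)=F_\infty(\psi)-\frac{L^3\,\mathcal C(\psi)}{2\pi a}.\tag{1.4}$$

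We denote by $E_L(a)$ the infimum of $F_a$ over normalized $\psi$.

*Notation.* We write $\int_k=L^{-3}\sum_k$ and $\bar dk=dk/(2\pi)^3$. The relation $x\lesssim y$ means $x\le Cy$ with a universal constant $C$.

## 2 Main results

Consider normalized states $\psi_L\in D(F_a)$ along a sequence $L\to\infty$ with $N_\sigma/L^3\to\rho_\sigma>0$, and let $\rho=\rho_\uparrow+\rho_\downarrow$. Extend their momentum distributions to piecewise constant functions on $\mathbb R^3$. We say that the sequence defines a *limit state* $(e,\mathcal C,n_\sigma)$ if $L^{-3}F_a(\psi_L)\to e$, if $\mathcal C(\psi_L)\to\mathcal C$, and if the momentum distributions converge weak-$*$ in $L^\infty$ to $n_\sigma$. It is a *limit ground state* if, in addition, $F_a(\psi_L)-E_L(a)=o(L^3)$.

**Theorem 2.1.** *Let $1/a\in\mathbb R$ and $m>0$. For every normalized $\psi\in D(F_a)$, with $\mathcal C=\mathcal C(\psi)$,*

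$$\sum_\sigma\int_k(k^2+m^2)\Big(\sqrt{n_\sigma(k)}-\frac{\sqrt{\mathcal C}}{k^2+m^2}\Big)^2+\frac{\mathcal C}{2\pi}\Big(m-\frac1a-\sum_{0\ne z\in L\mathbb Z^3}\frac{e^{-m|z|}}{|z|}\Big)\le\frac{F_a(\psi)+m^2N}{L^3}.\tag{2.1}$$

*Every limit state satisfies*

$$\sum_\sigma\int_{\mathbb R^3}k^2\Big(\sqrt{n_\sigma(k)}-\frac{\sqrt{\mathcal C}}{k^2}\Big)^2\bar dk\le e+\frac{\mathcal C}{2\pi a}.\tag{2.2}$$

By the Cauchy–Schwarz inequality, (2.2) gives Tan's law in the form

$$K^{-3}\int_{K\le|k|\le2K}\big|\,|k|^4n_\sigma(k)-\mathcal C\,\big|\,dk=o(K^{-1/2})\qquad(K\to\infty).$$

For large $m$, (2.1) bounds $F_a$ from below and $\mathcal C$ from above. No separate stability theorem is therefore needed, and every sequence with bounded energy density has a subsequence defining a limit state. The left side of (2.1) is convex in $(n_\sigma,\mathcal C)$, so the inequality extends to mixed states.

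To state the result at weak coupling, let $k_\sigma=(6\pi^2\rho_\sigma)^{1/3}$ and $\nu_\sigma(k)=|n_\sigma(k)-1(|k|<k_\sigma)|$. With $q=r+s-p$, set

$$\varphi_0(r,s,p)=\frac{1(|r|<k_\uparrow<|p|,\ |s|<k_\downarrow<|q|)}{p^2+q^2-r^2-s^2}.$$

Belyakov's distribution is

$$\nu^B_\uparrow(k)=\iint\varphi_0(r,s,k)^2\,\bar dr\,\bar ds+\iint\varphi_0(k,s,p)^2\,\bar ds\,\bar dp ,$$

and $\nu^B_\downarrow$ is obtained by exchanging the spins. We also define

$$e_*=e_0+8\pi a\rho_\uparrow\rho_\downarrow+(8\pi a)^2\mathcal F,\qquad e_0=\tfrac35\sum_\sigma k_\sigma^2\rho_\sigma,$$

$$\mathcal F=\int_{|r|<k_\uparrow}\bar dr\int_{|s|<k_\downarrow}\bar ds\int\bar dp\,\Big(\frac1{4p^2}+\frac1{4q^2}-\varphi_0\Big).$$

This is the Huang–Yang energy. For equal densities, $(8\pi)^2\mathcal F=\frac4{35}(11-2\log2)(9\pi)^{2/3}\rho^{7/3}$; see [12].

**Theorem 2.2.** *There are $c,\delta>0$ such that, if $a<0$ and $\rho^{1/3}|a|\le c$, every limit ground state satisfies*

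$$\sum_\sigma\int\min\{|k^2-k_\sigma^2|,\rho^{2/3}\}\,\big|\nu_\sigma(k)-(8\pi a)^2\nu_\sigma^B(k)\big|\,\bar dk\lesssim a^2\rho^{7/3}(\rho^{1/3}|a|)^\delta\tag{2.3}$$

*and*

$$|e-e_*|\lesssim a^2\rho^{7/3}(\rho^{1/3}|a|)^\delta .\tag{2.4}$$

By (1.4), $L^{-3}E_L$ is a concave and nondecreasing function of $\alpha=-1/a$. It is locally bounded uniformly in $L$, so along a subsequence it converges to a function $e(\alpha)$.

**Corollary 2.3.** *Along such a subsequence, every limit ground state, at any $\alpha\in\mathbb R$, satisfies*

$$\mathcal C>0\qquad\text{and}\qquad e'(\alpha+)\le\frac{\mathcal C}{2\pi}\le e'(\alpha-).$$

*For $a<0$ and small $\rho^{1/3}|a|$, one has $|\mathcal C-16\pi^2a^2\rho_\uparrow\rho_\downarrow|\lesssim a^2\rho^2(\rho^{1/3}|a|)^{1/2}$.*

*Remark.* We do not prove pointwise convergence of $|k|^4n_\sigma(k)$, nor Tan's formula for the energy. The weight in (2.3) vanishes on the Fermi surface, so the theorem does not resolve the thin layer in which pairing is expected. The masses must be equal, and we have not optimized $\delta$.

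### 2.1 Proof outline

In Section 3 we approximate $F_a$ by lattice Hamiltonians and bound the amplitude of a close pair in terms of $\sqrt{n_\sigma}$. This proves Theorem 2.1. An IMS argument then shows that suitable lattice trial states give upper bounds on $E_L(a)$.

In Section 4 we apply the pair bound to the high momenta only. What remains is a weak and smooth interaction, which we treat to second order using estimates at positive density that are proved in the appendix. The resulting lower bound has a positive remainder, which controls the momentum distribution. Section 5 gives the matching upper bound, and Section 6 completes the proofs.

## 3 Properties of the quadratic form

### 3.1 Lattice regularization

We use the regularization that is standard in physics [24]. Replace $\mathbb T$ by $(\varepsilon\mathbb Z/L\mathbb Z)^3$, with $L/\varepsilon\in\mathbb N$, and write $\int_x=\varepsilon^3\sum_x$. Momenta lie in $[-\pi/\varepsilon,\pi/\varepsilon)^3$ and are added modulo $2\pi/\varepsilon$. Lattice functions are identified with trigonometric polynomials with these frequencies.

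Let $\hat c_{p\sigma}$ be the annihilation operators. For functions $f(p)$ and $\Phi(p,q)$, set

$$c_{x\sigma}[f]=L^{-3/2}\sum_pf(p)e^{ipx}\hat c_{p\sigma},\qquad b_x[\Phi]=L^{-3}\sum_{p,q}\Phi(p,q)e^{i(p+q)x}\hat c_{q\downarrow}\hat c_{p\uparrow}.$$

We omit $x$ when $x=0$, and the bracket when the function equals $1$. With $\check f(x)=\int_pf(p)e^{ipx}$ and $\|f\|_2^2=\int_p|f|^2$, we have $c_x[f]=\int_y\check f(x-y)c_y$ and $\|c_x[f]\|=\|f\|_2$.

Let $\langle O\rangle_\psi$ be the expectation of $O$ averaged over all translates of $\psi$, and $\|O\|_\psi^2=\langle O^*O\rangle_\psi$. Then $\|OO'\|_\psi\le\|O\|\|O'\|_\psi$ and $\|c_\sigma[f]\|_\psi^2=\int_p|f|^2n_\sigma$.

The kinetic energy $T$ is the second quantization of $\omega(p)=4\varepsilon^{-2}\sum_{j=1}^3\sin^2(\varepsilon p^j/2)$. The Hamiltonian is

$$H=T-g\int_xb_x^*b_x=T-g\,\Gamma^*\Gamma,\qquad\frac1g=\gamma-\frac1{8\pi a},\qquad\gamma=\int_{[-\pi/\varepsilon,\pi/\varepsilon)^3}\frac{\bar dp}{2\omega(p)} .$$

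Note that $g>0$ for small $\varepsilon$, and $g\to0$ as $\varepsilon\to0$. On the lattice, $G=(T+1)^{-1}$. For $\psi=\phi+G\Gamma^*\xi$ we define

$$F^\varepsilon(\phi,\xi):=\langle\psi,T\psi\rangle-2\operatorname{Re}\langle\xi,\Gamma\psi\rangle+g^{-1}\|\xi\|^2=\langle\psi,H\psi\rangle+g^{-1}\|\xi-g\Gamma\psi\|^2.\tag{3.1}$$

Expanding $\langle\phi,(T+1)\phi\rangle$ shows that $F^\varepsilon$ is given by (1.3), with $T$ in place of $H_0$ and with

$$\mathcal L_\varepsilon=\gamma-\int_p\Big(\omega(p)+\omega(P-p)+\sum_l\omega(k_l)+1\Big)^{-1}$$

in place of $\mathcal L$. Poisson summation and dominated convergence give $\mathcal L_\varepsilon\to\mathcal L$ pointwise, and likewise

$$\lim_{\varepsilon\to0}\Big(\gamma-\int_p\frac1{2(\omega+m^2)}\Big)=\frac1{8\pi}\Big(m-\sum_{0\ne z\in L\mathbb Z^3}\frac{e^{-m|z|}}{|z|}\Big).\tag{3.2}$$

We shall also use the one-particle heat kernel $P_\tau\ge0$, which has integral $1$. Integration by parts in its Fourier integral gives, for every $n$,

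$$P_\tau(x)\le C_n\,s^{-3}(1+|x|/s)^{-n},\qquad s=\varepsilon+\sqrt\tau,\quad\tau\le2.\tag{3.3}$$

**Lemma 3.1.** *For $\psi=\phi+G\Gamma^*\xi\in D(F_a)$ there are antisymmetric lattice functions $\psi_\varepsilon=\phi_\varepsilon+G\Gamma^*\xi_\varepsilon$ such that $\psi_\varepsilon\to\psi$ and $\xi_\varepsilon\to\xi$ in $L^2$, and $F^\varepsilon(\phi_\varepsilon,\xi_\varepsilon)\to F_a(\psi)$.*

*Proof.* The form (1.3) is continuous on $H^1\times H^{1/2}$. For the last sum this is a Schur test. Pick particles $i\in I\setminus I'$ and $i'\in I'\setminus I$, and use

$$2|\hat\xi_I\hat\xi_{I'}|\le\frac{1+k_{i'}^2}{1+k_i^2}|\hat\xi_I|^2+\frac{1+k_i^2}{1+k_{i'}^2}|\hat\xi_{I'}|^2,\qquad\sum_k\frac1{(1+k^2)(1+k^2+k'^2)}\le\frac{C_L}{(1+k'^2)^{1/2}} .$$

Symmetric truncation of the Fourier series and a diagonal argument thus reduce the claim to trigonometric polynomials $\phi$ and $\xi$. For these we take $\phi_\varepsilon=\phi$ and $\xi_\varepsilon=\xi$. Then $\psi_\varepsilon\to\psi$ by dominated convergence. All other terms in (1.3) are finite sums, which converge term by term. ∎

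### 3.2 A bound on the pair amplitude

Estimating one of two fermionic operators by its norm is a familiar device [1, 14]. We apply it along a path adapted to the state.

**Lemma 3.2.** *For real $f$ and normalized $\psi$,*

$$\|b[f\otimes f]\|_\psi\le\frac12\sum_\sigma\int_pf^2\sqrt{n_\sigma}.$$

*Proof.* For $\eta>0$ let $f_\sigma=f\exp(-\tau(n_\sigma+\eta)^{-1/2})$, and let a dot denote $\partial_\tau$. Then $\|c_\sigma[\dot f_\sigma]\|_\psi\le\|f_\sigma\|_2$. Differentiating $c_\downarrow[f_\downarrow]c_\uparrow[f_\uparrow]$ gives

$$b[f\otimes f]=\int_0^\infty\big(c_\uparrow[f_\uparrow]\,c_\downarrow[\dot f_\downarrow]-c_\downarrow[f_\downarrow]\,c_\uparrow[\dot f_\uparrow]\big)\,d\tau .$$

We bound the left factors by their operator norms and obtain

$$\|b[f\otimes f]\|_\psi\le2\int_0^\infty\|f_\uparrow\|_2\|f_\downarrow\|_2\,d\tau\le\sum_\sigma\int_0^\infty\|f_\sigma\|_2^2\,d\tau=\frac12\sum_\sigma\int_pf^2\sqrt{n_\sigma+\eta}.$$

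Now let $\eta\to0$. ∎

*Proof of Theorem 2.1.* Let $\psi=\phi+G\Gamma^*\xi$ be a normalized lattice function and $Z=L^{-3/2}\|\xi\|$. Since $\|\Gamma\psi\|=L^{3/2}\|b\|_\psi$, Lemma 3.2 with $f=1$ and (3.1) give

$$L^{-3}F^\varepsilon\ge\sum_\sigma\int_p\big(\omega n_\sigma-Z\sqrt{n_\sigma}\big)+\frac{Z^2}g.$$

Completing the square, we find

$$\frac{F^\varepsilon+m^2N}{L^3}\ge\sum_\sigma\int_p(\omega+m^2)\Big(\sqrt{n_\sigma}-\frac Z{2(\omega+m^2)}\Big)^2+Z^2\Big(\frac1g-\int_p\frac1{2(\omega+m^2)}\Big).\tag{3.4}$$

Apply this to the functions of Lemma 3.1, normalized. Then $Z^2\to4\mathcal C(\psi)$, and (3.2) and Fatou's lemma yield (2.1).

The integrand in (2.1) is nonnegative and convex in $n_\sigma$. Its integral over any compact set is therefore lower semicontinuous under weak-$*$ convergence. Letting $L\to\infty$ and then $m\to0$ gives (2.2). ∎

With $\xi=g\Gamma\psi$ and a large $m$, independent of $\varepsilon$, (3.4) also gives

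$$\|g\Gamma\psi\|^2\le\langle\psi,(H+m^2N)\psi\rangle.\tag{3.5}$$

### 3.3 IMS localization

A natural trial state has $1/r$ singularities in several pairs at once, and then its charges $\xi_I$ need not lie in $H^{1/2}$. We remove simultaneous collisions by localization. Let

$$W=\sum_{\mathfrak m}\prod_{I\in\mathfrak m}(r_I+\varepsilon)^{-1},$$

where $\mathfrak m$ runs over all sets of disjoint pairs, including the empty set. In this subsection, constants may depend on everything except $\varepsilon$ and the parameter $\eta$ below.

**Proposition 3.3.** *Let $a<0$ and let $L$ be large. If $\psi_\varepsilon$ are normalized antisymmetric lattice functions with $|\psi_\varepsilon|\le CW$, then*

$$E_L(a)\le\liminf_{\varepsilon\to0}\langle\psi_\varepsilon,H\psi_\varepsilon\rangle.$$

*Proof.* Pass to a subsequence along which the energies converge to the lower limit, which we may assume to be finite.

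*Part 1: Localization.* Let $R=\min_{I\ne I'}\max\{r_I,r_{I'}\}$. We claim that

$$\int_{R\le r}W^2\le Cr^2\qquad(\varepsilon\le r\le1).\tag{3.6}$$

It suffices to integrate $\prod_{I''\in\mathfrak m}(r_{I''}+\varepsilon)^{-2}$ over the set $r_I,r_{I'}\le r$. If both pairs belong to $\mathfrak m$, the result is at most $Cr^2$. If $I\notin\mathfrak m$, drop the constraint on $I'$. The graph $\mathfrak m\cup\{I\}$ is a forest, and integrating edge by edge gives $Cr^3$. This proves (3.6).

For small $\eta$, let $\vartheta$ equal $0$ for $R\le\eta^2$ and $\pi/2$ for $R\ge\eta$, and be affine in $\log R$ in between. Put $J_1=\sin\vartheta$ and $J_2=\cos\vartheta$. These functions are symmetric and commute with the interaction. For $\varepsilon\ll\eta^2$, the lattice IMS formula and (3.6), summed over dyadic ranges of $R$, give

$$\Big|\sum_{i=1}^2\langle J_i\psi_\varepsilon,HJ_i\psi_\varepsilon\rangle-\langle\psi_\varepsilon,H\psi_\varepsilon\rangle\Big|\le\frac C{(\log\eta)^2}\int_{\eta^2/2\le R\le2\eta}\frac{W^2}{R^2}\le\frac C{|\log\eta|}.$$

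Moreover, $\|J_2\psi_\varepsilon\|^2\le C\eta^2$, and $H\ge-C$ by (3.5). Hence $\psi'_\varepsilon=J_1\psi_\varepsilon$ satisfies

$$\langle\psi'_\varepsilon,H\psi'_\varepsilon\rangle\le\langle\psi_\varepsilon,H\psi_\varepsilon\rangle+\frac C{|\log\eta|},\qquad\|\psi'_\varepsilon\|^2\ge1-C\eta^2.\tag{3.7}$$

*Part 2: The limit $\varepsilon\to0$.* Set $\xi_\varepsilon=g\Gamma\psi'_\varepsilon$ and $\phi_\varepsilon=\psi'_\varepsilon-G\Gamma^*\xi_\varepsilon$, so that $\langle\psi'_\varepsilon,H\psi'_\varepsilon\rangle=F^\varepsilon(\phi_\varepsilon,\xi_\varepsilon)$. By (3.5) we may assume that $\xi_\varepsilon\rightharpoonup\xi$ in $L^2$.

For $I\ne I'$, the supports of $\Gamma_I^*\xi_{\varepsilon,I}$ and $\Gamma_{I'}^*\xi_{\varepsilon,I'}$ have distance at least $\eta^2/2$. Write $G=\int_0^\infty e^{-\tau(T+1)}d\tau$. By (3.3), the range $\tau\le\tau_0$ contributes at most $C_\eta\tau_0$ to the off-diagonal terms of $F^\varepsilon$. The range $\tau\ge\tau_0$ converges as $\varepsilon\to0$, because $e^{-\tau_0T/2}\Gamma_I^*$ converges in Hilbert–Schmidt norm. In particular, the off-diagonal terms are bounded.

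The inequality $(s+t)^{-1}\le(4s)^{-1}+(4t)^{-1}$ gives $\mathcal L_\varepsilon\ge\gamma-\int_p(2\omega+1)^{-1}$, which by (3.2) is positive for large $L$. Thus $\phi_\varepsilon$ is bounded in $H^1$, with a weak limit $\phi$, and Fatou's lemma shows that $\xi_I\in H^{1/2}$. The operator $G\Gamma^*$ is uniformly bounded from $L^2$ to $H^{1/4}$, so $\psi'_\varepsilon$ converges in $L^2$ to $\psi'=\phi+G\Gamma^*\xi\in D(F_a)$.

Letting $\varepsilon\to0$ and then $\tau_0\to0$, we see that the off-diagonal terms converge to those of $F_a(\psi')$. The other terms are lower semicontinuous. Hence

$$E_L(a)\|\psi'\|^2\le F_a(\psi')\le\liminf_{\varepsilon\to0}\langle\psi'_\varepsilon,H\psi'_\varepsilon\rangle.$$

The claim follows from (3.7) as $\eta\to0$. ∎

## 4 A lower bound at weak coupling

### 4.1 Cutoffs and notation

From now on $a<0$ and $\lambda=8\pi|a|$, so that $1/g=\gamma+1/\lambda$. By scaling we may assume $6\pi^2\rho=1/8$. We set

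$$M=\lambda^{-\delta_0},\qquad\kappa=M^{-32}.$$

We write $x\preceq y$, or $x=\mathcal O(y)$, if $|x|\lesssim M^Cy$ with a universal $C$. Only finitely many such exponents occur. We fix $\delta_0>0$ so small that $M^C\lambda^{1/2}\le1/M$ for all of them.

The statements of Sections 4 and 5 hold for small $\lambda$, for $L$ large depending on $\lambda$ and the densities, and for $\varepsilon$ small depending on $\lambda$ and $L$. In particular, $1/L\le\lambda\le\kappa$ and $g\le\lambda^3$. "The limit" means $\varepsilon\to0$ followed by $L\to\infty$. Quantities that vanish in the limit are absorbed into the error terms.

Let $S_\sigma$ be a set of $N_\sigma$ momenta with the lowest values of $\omega$, and let $\mu_\sigma=\max_{S_\sigma}\omega\le1/2$. Let $\Omega$ be the corresponding Slater determinant. Define $d_{p\sigma}=\hat c_{p\sigma}^*$ for $p\in S_\sigma$ and $d_{p\sigma}=\hat c_{p\sigma}$ otherwise, so that $d_{p\sigma}\Omega=0$. We write $\nu^\psi_\sigma(p)=\|d_{p\sigma}\psi\|^2$ and $d_\sigma(f)=L^{-3/2}\sum_pf(p)d_{p\sigma}$.

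Fix a smooth nondecreasing function $\chi$ that equals $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$. Set

$$\ell_\sigma=1-\chi\Big(\frac{\omega-\mu_\sigma}\kappa\Big),\qquad\theta_\sigma=\chi\Big(\frac{\omega-\mu_\sigma}\kappa-4\Big),\qquad u=\chi\Big(\frac\omega{M^2}-1\Big),$$

$$\zeta=1-\chi\Big(\frac\omega{M^{10}}-1\Big),\qquad\zeta'=1-\chi\Big(\frac\omega{M^{10}}-2\Big).$$

Below we always have $q=r+s-p$ and

$$\ell=\ell_\uparrow(r)\ell_\downarrow(s),\qquad\Theta=\theta_\uparrow(p)\theta_\downarrow(q),\qquad D=\omega_p+\omega_q-\omega_r-\omega_s,$$

where $\omega_p=\omega(p)$. On the support of $\ell\Theta$ we have $D\ge6\kappa$. We write $\mathsf S(\Phi)=\int_{r\in S_\uparrow}\int_{s\in S_\downarrow}\Phi(r,s)$.

A smooth function of several momenta is called *tame* if the radius of its support and its derivatives of each fixed order are $\mathcal O(1)$. Integration by parts then gives $\|\check\Phi\|_1\preceq1$. Let

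$$\Xi=\gamma-\int_p\frac\Theta D,\qquad\Pi'=\int_p\frac{\Theta(1-\Theta)}D,\qquad\mathcal F_M=\mathsf S(\Xi-\Pi').$$

**Lemma 4.1.** *The functions $\ell\,\Xi$ and $\ell\,\Pi'$ are restrictions of tame functions, and $|\mathcal F_M-\mathcal F|\lesssim\kappa$.*

*Proof.* In $\Pi'$ only bounded $p$ contribute. For $\Xi$, let $s_p=\omega_p+1$ and write

$$\Xi=\Big(\gamma-\int_p\frac1{2s_p}\Big)+\int_p\Big(\frac1{4s_p}+\frac1{4s_q}-\frac\Theta D\Big).$$

For large $p$ the last integrand equals

$$\frac{(s_p-s_q)^2}{4s_ps_q(s_p+s_q)}-\frac{2+\omega_r+\omega_s}{D(s_p+s_q)}.$$

This expression and its derivatives in $r$ and $s$ are bounded by $C|p|^{-4}$, which proves the first claim.

By dominated convergence and (3.2), $\mathcal F_M$ tends in the limit to the integral defining $\mathcal F$, with $\varphi_0$ replaced by $\Theta(2-\Theta)\varphi_0$. The two integrands differ only on the set $\Sigma$ where $p^2<k_\uparrow^2+5\kappa$ or $q^2<k_\downarrow^2+5\kappa$. Since $\varphi_0\le|r^2-k_\uparrow^2|^{-1/2}|s^2-k_\downarrow^2|^{-1/2}$,

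$$\iiint_\Sigma\varphi_0\,\bar dr\,\bar ds\,\bar dp\lesssim\kappa.\tag{4.1}$$

∎

We measure the distance of a normalized state $\psi$ from the Fermi sea by

$$X(\psi)=\sum_\sigma\int_p\min\{|\omega-\mu_\sigma|,1\}\,\nu_\sigma^\psi,\qquad\mathsf x=X(\psi)^{1/2}+\lambda\lesssim1 .$$

A *local polynomial* $O_x$ is a finite sum of terms

$$\int_{y_1}\cdots\int_{y_n}K(y_1,\dots,y_n)\,c^\#_{x+y_1}[\zeta']\cdots c^\#_{x+y_n}[\zeta'],\qquad\|K\|_1\preceq1,$$

where $c^\#$ is $c$ or $c^*$ with either spin. An operator is *tame* if it equals $\int_xO_x$ for an even local polynomial. The following lemma plays the role of the positive density Lieb–Thirring inequality in [19]. It is proved in the appendix.

**Lemma 4.2.**

*(a) Let $|f_i|\le1$ be supported in $\operatorname{supp}\zeta'$, each either inside or outside the Fermi sea of its spin. Then*

$$\|d(f_1)\|_\psi\lesssim\mathsf x^{1/2},\qquad\|d(f_1)d(f_2)\|_\psi\preceq\mathsf x^{3/4},\qquad\|d(f_1)d(f_2)d(f_3)\|_\psi\lesssim M^{15}\mathsf x .$$

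*(b) A local polynomial satisfies $\|O\|\preceq1$ and $|\langle O\rangle_\psi-\langle O\rangle_\Omega|\preceq\mathsf x^{1/2}$. The commutator of a tame operator with a local polynomial, or with $c_x^\#$, is a local polynomial.*

*(c) If $O_x$ is an odd local polynomial and $\hat O_k=L^{-3/2}\int_xe^{-ikx}O_x$, then $\{\hat O_k,\hat O_k^*\}$ is $L^{-3}$ times a tame operator, uniformly in $k$. In particular, $\|\hat O_k\|\preceq1$.*

### 4.2 Localization in momentum space

Let $\tilde T$ be the second quantization of $\tilde\omega=(1-u^2)\omega+2u^2$. Set

$$w=\zeta\otimes\zeta-\zeta u\otimes\zeta u,\qquad V=\int_xb_x[w]^*b_x[w],\qquad\gamma_M=\gamma-\int_p\frac{u^2}{2\omega}.$$

By (3.2) with $m=M$, we have $|\gamma_M|\lesssim M$.

**Proposition 4.3.** *We have $H\ge\tilde H:=\tilde T-\tilde gV$, with a constant $\tilde g$ satisfying $|\tilde g-\lambda+\lambda^2\gamma_M|\lesssim\lambda^2/M$.*

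*Proof.* Since $\zeta=1$ wherever $u\ne1$,

$$1=u\otimes u+w+(1-u)\otimes(1-\zeta)+(1-\zeta)\otimes(1-u).$$

Let $\psi$ be normalized and $Z=g\|b\|_\psi$. We apply Lemma 3.2 to the first term, and use $\|1-u\|_2\lesssim M^{3/2}$ for the last two. This gives

$$2Z\|b\|_\psi\le Z\sum_\sigma\int_pu^2\sqrt{n_\sigma}+2Z\|b[w]\|_\psi+\frac{Z^2}M+C_1M^4\sum_\sigma\int_{\omega\ge M^{10}}n_\sigma .$$

Put $v=2+C_1M^4\,1(\omega\ge M^{10})$. Then

$$\begin{aligned}L^{-3}\langle\psi,H\psi\rangle&=\sum_\sigma\int_p\omega n_\sigma-2Z\|b\|_\psi+\frac{Z^2}g\\&\ge\sum_\sigma\int_p\Big(\tilde\omega n_\sigma+u^2\big[(\omega-v)n_\sigma-Z\sqrt{n_\sigma}\big]\Big)+Z^2\Big(\frac1g-\frac1M\Big)-2Z\|b[w]\|_\psi .\end{aligned}$$

The square bracket is at least $-Z^2/(4(\omega-v))$. Define

$$\frac1{\tilde g}=\frac1g-\frac1M-\int_p\frac{u^2}{2(\omega-v)}.$$

Since $\int_pu^2v\,\omega^{-2}\lesssim1/M$, we have $|1/\tilde g-1/\lambda-\gamma_M|\lesssim1/M$. Finally, $Z^2/\tilde g-2Z\|b[w]\|_\psi\ge-\tilde g\|b[w]\|_\psi^2$. ∎

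### 4.3 The regular part

Let $\tilde D=\tilde\omega_p+\tilde\omega_q-\omega_r-\omega_s$, which is at least $6\kappa$ on the support of $\ell\Theta$. Define

$$\varphi=\frac{\ell\,\Theta\,w(p,q)}{\tilde D},\qquad\tilde B=L^{-3}\sum_{r,s,p}\varphi\;\hat c_{r\uparrow}^*\hat c_{s\downarrow}^*\hat c_{q\downarrow}\hat c_{p\uparrow},\qquad\tilde A=\tilde g(\tilde B^*-\tilde B).$$

The operators $V$, $\tilde B$ and $Q:=[\tilde B,\tilde T]=\int_xb_x[\ell]^*b_x[\Theta w]$ are tame.

**Proposition 4.4.** *For normalized $\Psi$ and $\psi=e^{-\tilde A}\Psi$,*

$$L^{-3}\langle\Psi,H\Psi\rangle\ge e_*+\tfrac12X(\psi)-C\lambda^2/M.$$

*Proof.* By Taylor's formula and Lemma 4.2(b),

$$e^{-\tilde A}\tilde He^{\tilde A}=\tilde T-\tilde g(V-Q-Q^*)+\tilde g^2\big[\tfrac12(Q+Q^*)-V,\ \tilde B^*-\tilde B\big]+\mathcal O(\lambda^3L^3)\tag{4.2}$$

in operator norm. Since the particle numbers are fixed,

$$\langle\tilde T\rangle_\psi-\langle T\rangle_\Omega=\sum_{\sigma,p}|\tilde\omega-\mu_\sigma|\,\nu_\sigma^\psi\ge L^3X(\psi).$$

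*Part 1: The first order term.* Normal order $b[w]^*b[w]$ with respect to $\Omega$. The constant term is $\rho_\uparrow\rho_\downarrow$. The quadratic terms have expectation $\sum_\sigma\rho_{-\sigma}\int_p(\zeta^2-1)n_\sigma\le0$. The operator $Q$ has no contractions.

By Lemma 4.2(a), every quartic monomial containing both a $d$ and a $d^*$ contributes $\mathcal O(\mathsf x^{3/2})$. The part of $V-Q-Q^*$ of type $dddd$ is

$$\int_xb_x[1_{S_\uparrow}\otimes1_{S_\downarrow}]^*\,b_x\big[w\,(1_{S_\uparrow^c}\otimes1_{S_\downarrow^c}-\Theta)\big].$$

Its integrand is a sum of a bounded number of monomials. Each contains a factor supported in $0\le\omega-\mu_\sigma\le5\kappa$, whose norm is $\lesssim\kappa^{1/2}$. By Lemma 4.2(a), the expectation per unit volume is $\lesssim\kappa^{1/2}M^{15}\mathsf x=\mathsf x/M$. The same holds for the adjoint. Thus

$$L^{-3}\langle V-Q-Q^*\rangle_\psi\le\rho_\uparrow\rho_\downarrow+C\mathsf x/M+\mathcal O(\mathsf x^{3/2}).$$

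*Part 2: The second order term.* By Lemma 4.2(b), we can evaluate the commutator in (4.2) in the state $\Omega$, at a cost $\mathcal O(\mathsf x^{1/2}L^3)$. Since $\tilde B\Omega=Q\Omega=0$, the result is

$$-L^3\,\mathsf S\Big(\int_p\frac{w^2\,\Theta(2-\Theta)}{\tilde D}\Big).$$

We claim that for $r\in S_\uparrow$ and $s\in S_\downarrow$,

$$\int_p\frac{w^2\,\Theta(2-\Theta)}{\tilde D}+\int_p\Big(\frac{u_p^2}{4\omega_p}+\frac{u_q^2}{4\omega_q}\Big)\le\int_p\frac{\Theta(2-\Theta)}D+\frac CM.\tag{4.3}$$

Where $u_p=u_q=0$, the integrands agree. Elsewhere $|p|\gtrsim M$ and $\Theta=1$, and

$$\begin{aligned}0\le w&\le\tfrac12(1-u_p^2)+\tfrac12(1-u_q^2)+\tfrac12(u_p-u_q)^2,\\\tilde D&\ge(1-u_p^2)(\omega_p-2)+(1-u_q^2)(\omega_q-2)+2.\end{aligned}\tag{4.4}$$

The Cauchy–Schwarz inequality gives

$$\frac{w^2}{\tilde D}\le\frac{1-u_p^2}{4(\omega_p-2)}+\frac{1-u_q^2}{4(\omega_q-2)}+\frac{(u_p-u_q)^4}8 .$$

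Here $|u_p-u_q|\lesssim1/M$, and this difference vanishes unless $|p|\lesssim M$. The integrand on the left of (4.3) is therefore at most

$$\frac1{4\omega_p}+\frac1{4\omega_q}+C|p|^{-4}\le\frac1D+C'|p|^{-4}.$$

Summing over $|p|\gtrsim M$ proves (4.3).

*Part 3: Conclusion.* We insert the expansion of $\tilde g$ from Proposition 4.3. By (4.3), the coefficient of $\lambda^2$ is at least $\mathcal F_M-C/M$. With Lemma 4.1 we obtain

$$L^{-3}\langle\Psi,H\Psi\rangle\ge e_*+X(\psi)-C\frac{\lambda^2+\lambda\mathsf x}M-\mathcal O\big(\lambda\mathsf x^{3/2}+\lambda^2\mathsf x^{1/2}+\lambda^3\big).$$

By Young's inequality, the error terms are bounded by $\frac12X(\psi)+C\lambda^2/M+\mathcal O(\lambda^{5/2})$. ∎

### 4.4 The momentum distribution

Let $y_\sigma(k)=\|d_{k\sigma}\tilde B^*\Omega\|^2$. Explicitly,

$$y_\uparrow(k)=\mathsf S\big(\varphi(\cdot,\cdot,k)^2\big)\quad(k\notin S_\uparrow),\qquad y_\uparrow(k)=\int_{s\in S_\downarrow}\int_p\varphi(k,s,p)^2\quad(k\in S_\uparrow),$$

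and similarly for $y_\downarrow$. These functions are bounded and have bounded support, uniformly in $L$ and $\varepsilon$. In the limit they converge almost everywhere to functions $y_\sigma^\infty$.

In the limit we have $\varphi=\varphi_0$ for $r,s$ in the Fermi balls, except in two regions. On $\Sigma$ we have $\varphi\le\varphi_0$. For $|p|\gtrsim M$, (4.4) gives $\varphi\lesssim M^{-2}1(|p|\lesssim M)$. Moreover, the distance $|k^2-k_\sigma^2|$ of each of the four momenta from its Fermi surface is at most $D$. Hence (4.1) yields

$$\int\min\{|k^2-k_\sigma^2|,1\}\,|y^\infty_\sigma-\nu_\sigma^B|\,\bar dk\lesssim\kappa+\frac1M,\qquad\int\min\{|k^2-k_\sigma^2|,1\}\,y^\infty_\sigma\,\bar dk\lesssim1.\tag{4.5}$$

**Proposition 4.5.** *If $\Psi$ is normalized and $L^{-3}\langle\Psi,H\Psi\rangle-e_*\lesssim\lambda^2/M$, then*

$$\sum_\sigma\int_k\min\{|\omega-\mu_\sigma|,1\}\,|\nu^\Psi_\sigma-\lambda^2y_\sigma|\lesssim\lambda^2M^{-1/2}.$$

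*Proof.* We omit the spin index. By Proposition 4.4, $\psi=e^{-\tilde A}\Psi$ satisfies $X(\psi)\lesssim\lambda^2/M$, and hence $\mathsf x\lesssim\lambda$. Let $R_k=[d_k,\tilde B^*]$. By Lemma 4.2(b) and (c),

$$e^{-\tilde A}d_ke^{\tilde A}=d_k+\tilde gR_k-\tilde g[d_k,\tilde B]+\mathcal O(\lambda^2).\tag{4.6}$$

All terms after the first vanish for $k\notin\operatorname{supp}\zeta$, so they are supported in a set of volume $\mathcal O(1)$.

The operator $\tilde B$ annihilates two particles outside the Fermi seas. Therefore $[c_0^\#,\tilde B]\Omega=0$. By Parseval's identity and Lemma 4.2(b),

$$\int_k\big(\|[d_k,\tilde B]\psi\|^2+\|R_k^*\psi\|^2\big)=\|[c_0,\tilde B]\|_\psi^2+\|[c_0^*,\tilde B]\|_\psi^2\preceq\lambda^{1/2}.\tag{4.7}$$

To evaluate $\|R_k\psi\|$ we pass to the anticommutator, as in [6]. Since $R_k^*\Omega=0$ and $\|R_k\Omega\|^2=y(k)$, Lemma 4.2(b) and (c) give

$$\|R_k\psi\|^2+\|R_k^*\psi\|^2=y(k)+\mathcal O(\lambda^{1/2}).$$

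Together with (4.7), this shows that $\int_k(\|R_k\psi\|-\sqrt y)^2\preceq\lambda^{1/2}$.

Now apply (4.6) to $\psi$. The left side has norm $\sqrt{\nu^\Psi(k)}$, so the triangle inequality gives

$$\int_k\min\{|\omega-\mu|,1\}\big(\sqrt{\nu^\Psi}-\lambda\sqrt y\big)^2\lesssim X(\psi)+\mathcal O(\lambda^{5/2})\lesssim\frac{\lambda^2}M.$$

The claim follows from the Cauchy–Schwarz inequality and the second bound in (4.5). ∎

## 5 An upper bound

As in [9, 12], we dress the Fermi sea with the exponential of a quartic operator. In our case this operator has no cutoff at large momenta. Let

$$B=L^{-3}\sum_{r,s,p}\frac{\ell\,\Theta}D\,\hat c_{r\uparrow}^*\hat c_{s\downarrow}^*\hat c_{q\downarrow}\hat c_{p\uparrow},\qquad A=\lambda(B^*-B),\qquad\psi_t=e^{tA}\Omega\quad(0\le t\le1).$$

These states have definite total momentum. In particular, $\|c_{x\sigma}\psi_t\|\lesssim1$.

**Proposition 5.1.** *We have $L^{-3}\langle\psi_1,H\psi_1\rangle\le e_*+C\lambda^2/M$. Moreover, $|\psi_1|\le C'W$ with $C'$ independent of $\varepsilon$.*

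### 5.1 A priori estimates

Define

$$\ell_{\sigma\tau}=\ell_\sigma e^{\tau(\omega-\mu_\sigma-2\kappa)},\qquad\theta_{\sigma\tau}=\theta_\sigma e^{-\tau(\omega-\mu_\sigma-2\kappa)},$$

and let $\ell_\tau$ and $\Theta_\tau$ be the corresponding tensor products. Then

$$B=\int_0^\infty d\tau\int_xb_x[\ell_\tau]^*\,b_x[\Theta_\tau],$$

and

$$|\check\ell_{\sigma\tau}(x)|\preceq e^{-\kappa\tau/2}(1+|x|)^{-4},\qquad\|\check\theta_{\sigma\tau}\|_1\preceq1,\qquad\|\theta_{\sigma\tau}\|_2\preceq\tau^{-3/4}.\tag{5.1}$$

The first bound, and the other two for $\tau\ge1$, follow from the smoothness and decay of the symbols. For $\tau\le1$ one uses that $1-\theta_\sigma$ is tame, together with $\|P_\tau\|_1=1$ and (3.3). The bounds (5.1) make all $\tau$-integrals below convergent.

Let $h_{x\sigma}=c_{x\sigma}[\theta^0_\sigma]$ with $\theta_\sigma^0=\chi((\omega-\mu_\sigma)/\kappa-3)$. Then $h_x\Omega=0$ and $[h_x,B]=0$, and $c_x[\theta_\tau]=\int_z\check\theta_\tau(x-z)h_z$.

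We use two elementary facts. The first is

$$e^{-tA}O\psi_t=O\Omega+\int_0^te^{-sA}[O,A]\psi_s\,ds.\tag{5.2}$$

The second is that, for real $f_\sigma$ and $f'_\sigma$, with $K_\sigma$ the inverse Fourier transform of $f_\sigma f_\sigma'$,

$$\big[b_y[f_\uparrow\otimes f_\downarrow],\,b_x[f'_\uparrow\otimes f'_\downarrow]^*\big]=(K_\uparrow K_\downarrow)(y-x)-\sum_\sigma K_{-\sigma}(y-x)\,c_{x\sigma}[f'_\sigma]^*c_{y\sigma}[f_\sigma].\tag{5.3}$$

**Lemma 5.2.** *For all spins, all $x$ and all unit cubes $\Lambda$,*

$$\|h_x\psi_t\|\preceq\lambda,\qquad\int_{y\in\Lambda}\|c_yh_x\psi_t\|^2\preceq\lambda^2,\qquad\|[b[\Phi],B]\psi_t\|\preceq\lambda\|\check\Phi\|_1 .$$

*Proof.* We have

$$[h_{x\sigma},B^*]=[c_{x\sigma},B^*]=\pm\int d\tau\int_z\check\theta_{\sigma\tau}(x-z)\,c_{z,-\sigma}[\theta_{-\sigma,\tau}]^*\,b_z[\ell_\tau]=:Y_{x\sigma}.$$

By (5.1), $\|Y_x\|\preceq1$, and Minkowski's inequality gives $\int_y\|\{c_y,Y_x\}\|^2\preceq1$. The first claim now follows from (5.2).

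Similarly, $[c_y,B]=\pm\int d\tau\int_z\check\ell_\tau(y-z)c_z[\ell_\tau]^*b_z[\Theta_\tau]$. For every vector $\Psi$ this implies

$$\|[c_y,B]\Psi\|\le\int_zK(y-z)\|c_{z\uparrow}\Psi\|\qquad\text{with }\|K\|_1\preceq1.$$

Let $\mathfrak n(t)^2$ be the supremum of the second quantity in the lemma over $x$, $\Lambda$ and the spins. Since

$$[c_yh_x,A]=\lambda\big(\{c_y,Y_x\}-Y_xc_y+Y_yh_x-[c_y,B]h_x\big),$$

(5.2) gives $\mathfrak n(t)\preceq\lambda\int_0^t(1+\mathfrak n(s))\,ds$. Gronwall's inequality proves the second claim.

For the third claim it suffices to bound $\|[c_{y'\downarrow}c_{y\uparrow},B]\psi_t\|$ uniformly in $y$ and $y'$. The commutator with $b_x[\ell_\tau]^*$ has the form (5.3). We are therefore led to the integrals

$$\int_x|\check\ell_\tau(y-x)|\Big(\|b_x[\Theta_\tau]\psi_t\|+\|c_{y'}b_x[\Theta_\tau]\psi_t\|\Big),$$

and to those with $y$ and $y'$ exchanged. In $b_x[\Theta_\tau]$ we bound one factor by its norm and write the other as $\check\theta_\tau*h$. The first two claims, translation invariance and (5.1) show that the integrals are $\mathcal O(\lambda\tau^{-3/4}e^{-\kappa\tau/2})$. ∎

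If $\Phi$ is tame and supported in $\operatorname{supp}\ell$, then $\|b[\Phi]\|\preceq1$ and $[b[\Phi],B^*]=0$. Lemma 5.2 and (5.2) give, for two such real functions,

$$\|[b[\Phi],A]\psi_t\|\preceq\lambda^2,\qquad\langle b[\Phi]\psi_t,b[\Phi']\psi_t\rangle=\mathsf S(\Phi\Phi')+\mathcal O(\lambda^2).\tag{5.4}$$

Next let $\Phi=f_\uparrow\otimes f_\downarrow$ be either $1$ or $\Theta$. By (5.3),

$$[b[\Phi],B^*]=b[\ell\,\Pi_\Phi]-R_\Phi,\qquad\Pi_\Phi=\int_p\frac{\Phi\,\Theta}D,\tag{5.5}$$

where

$$R_\Phi=\sum_\sigma\int d\tau\int_x(f_{-\sigma}\theta_{-\sigma,\tau})^{\vee}(-x)\;c_{x\sigma}[\theta_{\sigma\tau}]^*\,c_\sigma[f_\sigma]\,b_x[\ell_\tau].$$

We have

$$\|R_\Phi\psi_t\|\preceq1,\qquad|\langle b[\ell]\psi_t,R_\Phi\psi_t\rangle|\preceq\lambda.\tag{5.6}$$

The first bound follows from (5.1) and $\|c_\sigma[f_\sigma]\psi_t\|\lesssim1$. For the second, move $c_{x\sigma}[\theta_{\sigma\tau}]^*$ to the other side of the inner product, commute it with $b[\ell]$, and apply Lemma 5.2.

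### 5.2 Proof of Proposition 5.1

*Part 1: The singular part of $\psi_t$.* We have $g\Pi_1=1-g(\lambda^{-1}+\Xi)$. Thus (5.5), (5.6) and Lemmas 4.1 and 5.2 give

$$[gb,A]\psi_t=\lambda b[\ell]\psi_t+\mathcal O(g).$$

Recall that $g\le\lambda^3$, and note that $\|gb\,\Omega\|\lesssim g$. By (5.2) and (5.4),

$$\|gb\,\psi_t-t\lambda\,b[\ell]\psi_t\|\preceq\lambda^3.\tag{5.7}$$

*Part 2: The energy.* We have $\frac d{dt}\langle H\rangle_{\psi_t}=2\lambda\operatorname{Re}\langle[B,H]\rangle_{\psi_t}$ and $[B,T]=\int_xb_x[\ell]^*b_x[\Theta]$. Using (5.5), and writing $\psi=\psi_t$,

$$L^{-3}\langle[B,H]\rangle_\psi=\langle b[\ell]\psi,b[\Theta]\psi\rangle-\langle b[\ell\Pi_1]\psi,gb\psi\rangle+\langle R_1\psi,gb\psi\rangle+\langle gb\psi,[b,B]\psi\rangle.$$

The last two terms are $\mathcal O(\lambda^2)$, by (5.6), (5.7) and Lemma 5.2. In the first two terms the divergences cancel. Indeed, since $g^{-1}-\Pi_1=\lambda^{-1}+\Xi$, together they equal

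$$\langle b[\ell(\lambda^{-1}+\Xi)]\psi,\,gb\psi\rangle-\langle b[\ell]\psi,\,b[1-\Theta]\psi\rangle.\tag{5.8}$$

By (5.4) and (5.7), the first inner product is $t\,\mathsf S(1+\lambda\Xi)+\mathcal O(\lambda^2)$.

The second inner product equals $\mathsf S(1)$ at $t=0$. Writing $1-\Theta=(1-\theta_\uparrow)\otimes1+\theta_\uparrow\otimes(1-\theta_\downarrow)$ shows that $\|b[1-\Theta]\psi\|\preceq1$. Its $t$-derivative is

$$\langle[b[\ell],A]\psi,\,b[1-\Theta]\psi\rangle+\langle b[\ell]\psi,\,[b[1-\Theta],A]\psi\rangle=\lambda\,\mathsf S(\Pi')+\mathcal O(\lambda^2),$$

by (5.4)–(5.6), Lemma 5.2 and the identity $\Pi_1-\Pi_\Theta=\Pi'$. Altogether,

$$L^{-3}\frac d{dt}\langle H\rangle_{\psi_t}=2\lambda(t-1)\rho_\uparrow\rho_\downarrow+2t\lambda^2\mathcal F_M+\mathcal O(\lambda^3).$$

We integrate over $t$ and use $\langle H\rangle_\Omega\le\langle T\rangle_\Omega$ and Lemma 4.1. This proves the energy bound.

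*Part 3: The pointwise bound.* Here constants may depend on everything except $\varepsilon$. In first quantization $B=\sum_IB_I$, where $B_I$ acts on the two variables of $I$ with kernel

$$\int d\tau\int_z\check\ell_{\uparrow\tau}(x'-z)\,\check\ell_{\downarrow\tau}(y'-z)\,\check\theta_{\uparrow\tau}(z-x)\,\check\theta_{\downarrow\tau}(z-y).$$

We have $|\check\theta_{\sigma\tau}|\le C(P_\tau+1)$ for $\tau\le1$, and $|\check\theta_{\sigma\tau}|\le C$ for $\tau\ge1$. By (3.3) and (5.1), the kernel is therefore bounded by $C/(|x-y|+\varepsilon)$.

Let $W_I$ be the part of $W$ coming from sets $\mathfrak m$ that involve neither particle of $I$. The function $1/|x|$ is locally square integrable. Hence $|\Psi|\le W$ implies

$$|B_I\Psi|\le CW_I\le CW,\qquad|B_I^*\Psi|\le\frac{CW_I}{r_I+\varepsilon}\le CW.$$

Thus $A$, and therefore $e^A$, is bounded in the norm $\sup|\Psi|/W$, uniformly in $\varepsilon$. Since $|\Omega|\le C$ and $W\ge1$, the claim follows. ∎

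## 6 Proof of Theorem 2.2 and Corollary 2.3

*Proof of Theorem 2.2.* Propositions 3.3 and 5.1 give $L^{-3}E_L(a)\le e_*+C\lambda^2/M$ for large $L$. Lemma 3.1, (3.1) and Proposition 4.4 give the matching lower bound. This proves (2.4).

Let $\psi_L$ define a limit ground state. By Lemma 3.1 and (3.1), for each $L$ we can choose an arbitrarily small $\varepsilon$ and a normalized lattice function $\Psi_L$ with

$$\|\Psi_L-\psi_L\|\le1/L,\qquad\langle\Psi_L,H\Psi_L\rangle\le F_a(\psi_L)+1.$$

The momentum distributions of $\Psi_L$ have the same weak-$*$ limits as those of $\psi_L$, and Proposition 4.5 applies to $\Psi_L$ for large $L$. By weak lower semicontinuity of the weighted $L^1$ norm,

$$\sum_\sigma\int\min\{|k^2-k_\sigma^2|,1\}\,|\nu_\sigma-\lambda^2y^\infty_\sigma|\,\bar dk\lesssim\lambda^2M^{-1/2}.$$

Combining this with (4.5) and undoing the scaling gives (2.3), with $\delta=\delta_0/2$. ∎

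*Proof of Corollary 2.3.* Use the states $\psi_L$ as trial states at another value $\alpha'$. By (1.4),

$$e(\alpha')\le e(\alpha)+(\alpha'-\alpha)\frac{\mathcal C}{2\pi}\qquad\text{for all }\alpha'\in\mathbb R.\tag{6.1}$$

This gives the bounds by the one-sided derivatives.

By (2.4), we have $e(\alpha')<e_0$ for large $\alpha'$, and $e(\alpha')\to e_0$ as $\alpha'\to\infty$. Since $e$ is nondecreasing, $e(\alpha)<e_0$ for every $\alpha$. Then (6.1) is incompatible with $\mathcal C=0$.

Finally, for large $\alpha$, (2.4) gives $|e(\alpha)-e_0+8\pi\rho_\uparrow\rho_\downarrow/\alpha|\lesssim\rho^{7/3}\alpha^{-2}$. Inserting this into (6.1) with $\alpha'=\alpha(1\pm(\rho^{1/3}|a|)^{1/2})$ proves the last claim. ∎

## A Estimates at positive density

Here we prove Lemma 4.2. As in [11, 19], we decompose according to the distance from the Fermi surface. Counting lattice points gives

$$\int_p1(|\omega-\mu_\sigma|\le s)\lesssim s\qquad(1/L\lesssim s\le1).$$

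*Part (a).* Choose $j_0\ge1$ with $2^{-j_0}$ comparable to $\mathsf x$. Write $f=\sum_{j=0}^{j_0}f^j$, where

- $f^0$ is supported in $|\omega-\mu_\sigma|>1/2$;
- $f^j$ is supported in $2^{-j-1}<|\omega-\mu_\sigma|\le2^{-j}$, for $0<j<j_0$;
- $f^{j_0}$ is supported in $|\omega-\mu_\sigma|\le2^{-j_0}$.

Then $\|d(f^j)\|\lesssim2^{-j/2}$ for $j\ge1$, and $\|d(f^0)\|\lesssim M^{15/2}$. Moreover,

$$\|d(f^j)\|_\psi\lesssim2^{j/2}\mathsf x\qquad(0\le j\le j_0).$$

For $j<j_0$ this follows from $\|d(f^j)\|_\psi^2=\int_p|f^j|^2\nu^\psi$ and the definition of $X$. For $j=j_0$ it follows from the norm bound.

In a product of $n$ such operators, anticommute a factor with the smallest index $j$ to the right, and bound the others by their norms. Summing over the indices gives

$$\|d(f_1)\cdots d(f_n)\|_\psi\lesssim M^{15(n-1)/2}\,\mathsf x\sum_{j=0}^{j_0}2^{j(2-n)/2}.$$

For $n=1,2,3$ the sum is bounded by a constant times $\mathsf x^{-1/2}$, $1+|\log\mathsf x|$ and $1$, respectively. This proves (a).

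*Part (b).* The norm bound follows from $\|c_x[\zeta']\|\preceq1$. Normal order a monomial with respect to $\Omega$. The constant term is its expectation in $\Omega$. Every other term has a $d$ on the right or a $d^*$ on the left, and is $\mathcal O(\mathsf x^{1/2})$ by (a).

The commutator of an even monomial with another monomial is a sum of terms, each containing one anticommutator of two fields. As a function of the distance, this anticommutator is $(\zeta'^2)^\vee$, or $\check\zeta'$ in the case of $c_x^\#$. Both have $L^1$ norm $\mathcal O(1)$, so the integral over the position of the even monomial produces a local polynomial.

*Part (c).* The same argument applies to the anticommutator of two odd monomials. It shows that $O'_x=\int_ye^{ik(y-x)}\{O_x,O_y^*\}$ is an even local polynomial, uniformly in $k$. Finally,

$$\hat O_k^*\hat O_k\le\{\hat O_k,\hat O_k^*\}=L^{-3}\int_xO'_x .$$

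∎
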